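# The hierarchical horseshoe is not minimax in sparse linear regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** In high-dimensional regression, the horseshoe prior is usually combined with a half-Cauchy hyperprior on its global scale. Whether the resulting posterior attains the minimax rate $s\log(ep/s)/n$ over $s$-sparse vectors has remained open. We show that it does not, even for Gaussian designs with vanishing restricted isometry constants, and we determine its exact worst-case rate. In squared prediction loss, this rate is $\min\{s\log^2(ep/s)/n,\,1\}$ if the noise variance is unknown and $\min\{s\log^2(ep/s)/n,\,(s\log(ep/s)/n)^{1/2}\}$ if it is known. In particular, the original horseshoe posterior can be inconsistent where the Lasso is consistent. In our example it shrinks the true coefficients to zero, although they lie far above the detection threshold. The results hold for all priors with polynomial tails of index less than two and all diffuse hyperpriors. Finally, we show that deliberately over-shrinking the global scale, in the spirit of oversmoothed heavy-tailed series priors, restores the minimax rate.

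## 1. Introduction

Continuous shrinkage priors are a standard Bayesian tool for regression with many more covariates than observations. They avoid a search over submodels. A small global scale pulls all coefficients towards zero, and heavy tails let a few of them escape. The best known example is the horseshoe [7]; see [6] for a survey. Much of its appeal comes from the fact that it needs no tuning, because the global scale receives a half-Cauchy hyperprior and is learned from the data.

The theory behind this practice concerns the normal means model. There, the horseshoe posterior contracts at the minimax rate when the scale is matched to the sparsity [23]. It contracts at a near-minimax rate when the scale is estimated or given a truncated half-Cauchy hyperprior [24]. Sharp multiple testing results in that model were obtained recently in [4].

Less is known in regression. Spike-and-slab priors attain optimal rates when the model size is strongly penalised [10, 17]. For priors with polynomial tails, Song and Liang [22] obtain the rate $s\log p/n$ with a very small deterministic scale. They point out that the adaptive choice of the scale is a nontrivial problem, and their experiments suggest that the normal means theory does not carry over. The horseshoe with its half-Cauchy hyperprior is treated in [11], in a multivariate model, through *fractional* posteriors. Han [18] gives precise risk expansions for nearly orthogonal designs, with the scale chosen by an oracle. To our knowledge, the rate of the ordinary posterior under the usual hyperprior has not been determined.

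The closest negative result we know of is due to Castillo and Mismer [9]. It concerns empirical Bayes with a Laplace slab in the normal means model, and the defect found there disappears with Cauchy tails.

Our starting point is an idea of Agapiou, Castillo and Egels [2], who build on [1]. For heavy-tailed series priors, they show that errors in the scale have one-sided consequences. A scale that is far too small costs only its logarithm, since the tails still reach the signal. A scale that is too large cannot be corrected by the data. Their proofs use tail probabilities instead of moments, and so cover the horseshoe. We bring this point of view to regression with correlated covariates, where the posterior does not factorise. It turns out that very weak correlations suffice to push a freely learned scale to the wrong side.

The paper makes three contributions.

1. We prove that the hierarchical horseshoe is rate-suboptimal, and sometimes inconsistent, on nearly orthogonal designs (Theorem 2). This is the main result.
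2. We prove a matching upper bound for arbitrary designs (Theorem 1), so the worst-case rate is identified up to constants.
3. We show that a hyperprior which keeps the scale too small gives the minimax rate, adaptively in the sparsity and the variance (Theorem 3).

*Sparse linear regression.* We observe $Y\sim\mathcal N(X\beta,\sigma^2I_n)$, where the $n\times p$ matrix $X$ has columns $X_1,\dots,X_p$. The law of the data is written $P_{\beta,\sigma}$. The true parameter is $(\beta_0,1)$, with law $P_0$ and expectation $E_0$. We set
$$L=\log(ep/s),\qquad \ell=sL,$$
and assume throughout that, as $n\to\infty$,
$$s\to\infty,\qquad n\le p,\qquad \ell/n\to0. \tag{1}$$
Then $L\to\infty$, $\log p=o(\ell)$ and $\ell/p=Le^{1-L}$. For a fixed $F>0$, let
$$\Theta_s=\{\beta\in\mathbb R^p:\ \beta\text{ has at most }s\text{ nonzero entries},\ \sqrt n\,\|\beta\|_\infty\le(p/s)^F\}.$$
We write $\|\cdot\|$ for the Euclidean norm. A design is *normalised* if $\max_j\|X_j\|^2\le2n$. It satisfies $\mathrm{RIP}(m)$ if
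$$\|v\|/2\le\|Xv\|/\sqrt n\le2\|v\|\quad\text{for all }v\text{ with at most }m\text{ nonzero entries.}$$
Under $\mathrm{RIP}(2s)$, the minimax rate for both $\|X(\beta-\beta_0)\|^2/n$ and $\|\beta-\beta_0\|^2$ is $\ell/n$ [21, 25]. The Lasso and Slope attain it under restricted eigenvalue conditions [5].

*Heavy-tailed priors.* Given a scale $\tau>0$, let $\Pi_\tau$ be the law of $\beta_j=\tau\zeta_j$, $1\le j\le p$. The $\zeta_j$ are i.i.d. with a density $h$ such that

- **(H1)** $h$ is symmetric, positive and nonincreasing on $(0,\infty)$;
- **(H2)** for some $\alpha\in(0,2)$, $h(x)\asymp x^{-1-\alpha}$ on $[1,\infty)$.

The Cauchy and horseshoe densities satisfy these conditions with $\alpha=1$ (see [7, Theorem 1] for the latter). We often use two direct consequences, valid for all $x>0$:
$$P(|\zeta|>x)\asymp(1\vee x)^{-\alpha},\qquad E[\zeta^2\mathbf 1_{|\zeta|\le x}]\le C_h\,x^2P(|\zeta|>x). \tag{2}$$

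*Diffuse hyperpriors.* The prior $\Pi$ is obtained by giving $(\tau,\sigma)$ a prior measure $\Lambda$ and then drawing $\beta\sim\Pi_\tau$. We call $\Lambda$ *diffuse* if the following hold.

- **(P1)** For some constant $b_0$, $\Lambda$ has density at least $p^{-b_0}$ on $[n^{-1/2}p^{-1/\alpha},\,n^{-1/2}]\times[1/2,2]$.
- **(P2)** Either $\Lambda$ is a probability measure, or $\sigma$ has the Jeffreys measure $d\sigma/\sigma$ and, given $\sigma$, $\tau$ is half-Cauchy with scale $t_n\sigma$ for some $t_n\le1$.

The *original horseshoe* of [7] is the second case of (P2) with $t_n=1$. The rescaled hyperprior of [20] is also diffuse. So is the truncated hyperprior of [24], rescaled by $n^{-1/2}$ and combined with an inverse gamma prior on $\sigma^2$. In the *known variance* case, $\sigma$ is fixed at $1$, $\Lambda$ is a probability measure on $\tau$, and the factor $[1/2,2]$ is dropped from (P1). The posterior is denoted by $\Pi[\,\cdot\mid Y]$.

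*Outline.* Section 2 gives the upper and lower bounds for diffuse hyperpriors. Section 3 treats the over-shrunk prior and Section 4 is a short discussion. All proofs are in Section 5.

## 2. Contraction rates for diffuse hyperpriors

Define
$$\varepsilon_n^2=\begin{cases}\min\{sL^2/n,\ 1\}&\text{if the variance is unknown,}\\[2pt] \min\{sL^2/n,\ (sL/n)^{1/2}\}&\text{if the variance is known.}\end{cases} \tag{3}$$
Its ratio to the minimax rate, $\Gamma=n\varepsilon_n^2/\ell$, satisfies $\Gamma\to\infty$ and $\Gamma\le L$.

### 2.1 Upper bound for arbitrary designs

**Theorem 1.** *Assume (1), (H1)–(H2) and (P1)–(P2). There is a constant $M$ such that, uniformly over normalised designs and $\beta_0\in\Theta_s$,*
$$E_0\Pi\big[\|X(\beta-\beta_0)\|^2>Mn\varepsilon_n^2\mid Y\big]\to0 .$$
*If in addition $X$ satisfies $\mathrm{RIP}(M\ell)$, then $E_0\Pi[\|\beta-\beta_0\|^2>M\varepsilon_n^2\mid Y]\to0$, with the same uniformity.*

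The proof is in Section 5.1. A diffuse hyperprior may give most of its mass to dense vectors, so the usual sieve argument is unavailable. We show instead that a heavy-tailed sum can hardly be large unless its projection on the span of a few summands is large (Lemma 6). Such a projection can be detected by a test.

### 2.2 Lower bound for nearly orthogonal designs

Let $Z$ be an $n\times p$ matrix with i.i.d. $\mathcal N(0,1)$ entries, let $S=\{1,\dots,s\}$, and fix $\delta\in(0,1]$. Define
$$X_i=Z_i\quad(i\in S),\qquad X_j=Z_j+\frac a{\sqrt s}\sum_{i\in S}Z_i\quad(j\notin S),\qquad a=\frac\delta{\sqrt\ell}. \tag{4}$$
The rows of $X$ are i.i.d. Gaussian, and all correlations between covariates are at most $\delta/(s\sqrt L)$. For this design, $P_{\beta,\sigma}$ is the joint law of $(X,Y)$. We write $\beta_S$ for the restriction of $\beta$ to $S$.

**Theorem 2.** *Assume (1), (H1)–(H2) and (P1)–(P2), and let $X$ be given by (4). There are a constant $c>0$ and deterministic numbers $A=A_n>0$ such that $\beta_0=A\mathbf 1_S$ satisfies $\|\beta_0\|\asymp\varepsilon_n$ and, for every $\kappa>0$,*
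$$E_0\Pi\Big[\ \|\beta_S\|\le\kappa\|\beta_0\|\ \text{ and }\ \|X(\beta-\beta_0)\|^2\ge c\,n\varepsilon_n^2\ \Big|\ Y\Big]\to1 .$$
*Moreover, the posterior mean $\bar\beta$ satisfies $\|\bar\beta_S\|/\|\beta_0\|\to0$ in $P_0$-probability.*

The posterior therefore discards the true variables, although they are not hard to find. Indeed $nA^2\asymp\Gamma L\gg L$. Suppose that $\log s\le(1-c')\log p$ for some $c'>0$. The statistic $X_j^\top Y/n$ has mean $A$ for $j\in S$ and mean $\delta A/\sqrt L$ otherwise. Its deviations are uniformly $O_P(\sqrt{\log p/n})=o_P(A)$. So the $s$ largest of these statistics identify $S$ exactly, with probability tending to one.

**Corollary 1.** *Under the assumptions of Theorem 1, there are vectors $\beta_0\in\Theta_s$ and deterministic normalised designs, satisfying $\mathrm{RIP}(m_n)$ with $m_n/s\to\infty$, such that for some $c>0$*
$$E_0\Pi\big[\|X(\beta-\beta_0)\|^2\ge cn\varepsilon_n^2\ \text{ and }\ \|\beta-\beta_0\|^2\ge c\varepsilon_n^2\mid Y\big]\to1 .$$
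*If $sL^2/n\to0$, one can take $m_n=M\ell$ for any fixed $M$.*

Thus (3) is the exact worst-case rate for prediction. It is also the exact rate for estimation under $\mathrm{RIP}(M\ell)$ when $sL^2=o(n)$. If the variance is unknown and
$$s\log(ep/s)\ll n\lesssim s\log^2(ep/s),$$
then $\varepsilon_n\asymp1$. In this range the original horseshoe posterior is **inconsistent** in both losses, although the minimax risk tends to zero.

The intuition is as follows. Letting the $s$ true coefficients escape from zero costs a multiple of $\ell$ in log prior mass. The prior has another way to fit the data. It can raise $\tau$ until about $k$ null coefficients reach a size $w$ below the detection threshold $\sqrt{L/n}$. A diffuse hyperprior charges almost nothing for this, and the data do not reveal these coefficients. Making all of them positive costs only $O(k)$. Through the correlations in (4), they then imitate a signal of norm about $akw$ on $S$. When $k$ is a small multiple of $\ell$, the imitation is cheaper than the truth, and its loss $kw^2$ can be as large as $sL^2/n$.

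**Remark 1** (empirical Bayes). Let the variance be known, and let $\hat\tau$ maximise the marginal likelihood over the interval in (P1), as in [24]. Theorem 2 also holds for the plug-in posterior at $\hat\tau$. See the end of Section 5.2.

## 3. Minimax rates by over-shrinking the scale

The scale matched to $K$ nonzero coefficients is roughly $n^{-1/2}(K/p)^{1/\alpha}$. Following the oversmoothing principle of [1, 2], we use a polynomially smaller one. Fix $\vartheta\ge1/2+2/\alpha$ and set
$$\tau=n^{-1/2}(K/p)^{\vartheta},\qquad P(K=j)\propto e^{-j\log(ep/j)},\quad 1\le j\le p. \tag{5}$$
The law of $K$ is a complexity prior of the kind used in [10, 17]. Here it only selects one scalar, and no submodels are involved. For the horseshoe one may take $\vartheta=5/2$. The parameter $\sigma$ is either known, or independent of $K$ with a fixed probability density bounded away from zero on $[1/2,2]$.

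**Theorem 3.** *Assume (1) and (H1)–(H2), and let $\tau$ be given by (5). There is a constant $M$ such that, uniformly over normalised designs and $\beta_0\in\Theta_s$,*
$$E_0\Pi\big[\|X(\beta-\beta_0)\|^2>Ms\log(ep/s)\mid Y\big]\to0.$$
*If in addition $X$ satisfies $\mathrm{RIP}(Ms)$, then $E_0\Pi[\|\beta-\beta_0\|^2>Ms\log(ep/s)/n\mid Y]\to0$.*

Both statements apply to the designs of Corollary 1. Compared with the deterministic scales of [22], the factor $\log p$ is replaced by the optimal $\log(ep/s)$.

## 4. Discussion

Theorems 2 and 3 use the same density $h$, so the loss is caused by the hyperprior. Recentring a half-Cauchy hyperprior at a small value does not help, because (P1) only asks for polynomially small mass. What works is an exponential penalty on large scales. Heavy tails make it affordable, since a scale that is polynomially too small changes only the constant in the rate.

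Our results are asymptotic, and the lower bound concerns the worst case over designs. The covariance matrix in (4) is close to the identity on sparse vectors, but it has one large and one small eigenvalue. We do not know whether the original horseshoe is minimax for i.i.d. Gaussian entries. We have also not treated bounded $s$, or signals beyond the bound in $\Theta_s$.

## 5. Proofs

Throughout, $n$ is large, $\Delta=\beta-\beta_0$ and $\xi=Y-X\beta_0$. We write $P_I$ for the orthogonal projection onto the span of $\{X_j:j\in I\}$, and set $N_m(y)=\max_{|I|\le m}\|P_Iy\|$. We use the Chernoff bound
$$P(\chi^2_n\le xn)\le(ex)^{n/2},\qquad x>0. \tag{6}$$

Let $R(\beta,\sigma)=dP_{\beta,\sigma}/dP_0$, so that
$$\log R(\beta,\sigma)=-n\log\sigma-\frac{\|\xi-X\Delta\|^2}{2\sigma^2}+\frac{\|\xi\|^2}2,$$
and let $D=\int R\,d\Pi$. For an event $\mathcal E$ and a set $B$ of parameters, which may depend on the data, Fubini's theorem gives
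$$E_0\Big[\mathbf 1_{\mathcal E}\int_BR\,d\Pi\Big]=\int P_{\beta,\sigma}\big(\mathcal E\cap\{(\beta,\sigma)\in B\}\big)\,d\Pi(\beta,\sigma). \tag{7}$$
Our events will be subsets of
$$\mathcal E^\circ=\{\|\xi\|\le2\sqrt n,\ \|Y\|\ge1\},$$
which has $P_0$-probability tending to one. By (7) and Lemma 1(ii), $D$ is almost surely finite on $\mathcal E^\circ$.

The same two facts give the following criterion. Let $\mathcal E\subset\mathcal E^\circ$ with $P_0(\mathcal E)\to1$. Suppose that $D\ge e^{-C_0\ell}$, put $u=(C_0+1)\ell$, and suppose that
$$\int P_{\beta,\sigma}\big(\mathcal E\cap\{(\beta,\sigma)\in B\}\big)\,d\Pi_\tau(\beta)\le Ce^{-u}\quad\text{for all }\tau>0,\ \sigma\le10. \tag{8}$$
Then (7) is at most $Cue^{-u}$, and hence $E_0\Pi[B\mid Y]\to0$. If the variance is known, only $\sigma=1$ is needed in (8).

### 5.1 Proof of Theorem 1

Lemma 2 with $\vartheta=1/\alpha$ and Lemma 1(i) give $D\ge e^{-C_0\ell}$. Let $u=(C_0+1)\ell$, so that $u=o(n)$. We check (8) for four sets, taking for $\mathcal E$ the intersection of the events used below.

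*The bound $sL^2$.* Let $C_*$ be the constant of Lemma 6, $m=s+\lceil C_*u\rceil$ and $r=30\sqrt{mL+u}$. Then $r^2\lesssim sL^2$. By Lemma 3, the set $\{N_m(X\Delta)>r\}$ satisfies (8).

Let $S_0$ be the support of $\beta_0$ and $Q=I_n-P_{S_0}$. Then $QX\Delta=\sum_{j\notin S_0}\zeta_jx_j$ with $x_j=\tau QX_j$. Suppose that $N_m(X\Delta)\le r$. Then $\|P_{S_0}X\Delta\|\le r$. Also, for $|I|\le C_*u$, the projection of $QX\Delta$ onto the span of $\{x_j:j\in I\}$ has norm at most $\|P_{I\cup S_0}X\Delta\|\le r$. So Lemma 6 yields, for every $\tau$,
$$\Pi_\tau\big(N_m(X\Delta)\le r,\ \|X\Delta\|>(C_*+1)r\big)\le2e^{-u}.$$
Hence (8) holds for $\{\|X\Delta\|>(C_*+1)r\}$.

*The bound $n$.* Let $\|X\Delta\|>4\sqrt n$ and $\sigma\le10$. Projecting $\xi$ onto the direction of $X\Delta$ gives $P_{\beta,\sigma}(\mathcal E^\circ)\le e^{-n/50}\le e^{-u}$.

*The bound $\sqrt{n\ell}$ for known variance.* The event $\{\|\xi\|^2\le n+\sqrt{nu}\}$ has $P_0$-probability tending to one. Let $\lambda=\|X\Delta\|^2\ge40\sqrt{nu}$, so that $\lambda\ge40u$. Under $P_{\beta,1}$, the Gaussian and chi-square tail bounds show that, with probability at least $1-2e^{-u}$,
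$$\|\xi\|^2\ge\lambda-2\sqrt{2u\lambda}+n-2\sqrt{nu}>n+\sqrt{nu}.$$

These three bounds prove the first claim, with some constant $M_1$.

*Estimation.* Under $\mathrm{RIP}(s+\lceil8u\rceil)$, Lemma 7 shows that (8) holds for the set
$$\{\|X\Delta\|^2\le M_1n\varepsilon_n^2,\ \|\Delta\|^2>C^2M_1\varepsilon_n^2\}.$$
This proves the second claim. ∎

### 5.2 Proof of Theorem 2 and Corollary 1

As in [8] and [2, Theorem 2], we compare the prior mass of a set with a lower bound on $D$. Here the lower bound comes from parameters far from the truth. Constants $c,C,C_1$ depend only on $h$. Statements for large $n$ may depend on all fixed quantities.

Fix $q\in(\alpha/2,\min(\alpha,1))$ and put $\gamma=q/\alpha-1/2\in(0,1/2)$. For a small $c_1\in(0,1)$, chosen below in terms of $h$ only, set
$$k=c_1\ell,\qquad w^2=\frac{\gamma\Gamma}{4n},\qquad\tau_1=w\,(k/p)^{1/\alpha}.$$
Then $kw^2=c_1\gamma\varepsilon_n^2/4$. Moreover $\sqrt n\tau_1\ge p^{-1/\alpha}$ and $\sqrt n\tau_1\to0$. Write $\theta=(\beta_j)_{j\notin S}$.

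**Step 1: the truth and its imitation.** Let $\nu$ be the law of $\tau_1\zeta$ conditioned on the asymmetric interval $[-w/2,w]$. By (2), this interval has probability at least $1-Ck/p$. We have
$$E_\nu\theta_j\asymp wk/p,\qquad E_\nu\theta_j^2\le Cw^2k/p,\qquad E_\nu|\theta_j|\le Cw(k/p)^{1/2+\gamma}. \tag{9}$$
For the first relation, symmetry leaves only the contribution of $(w/2,w]$, to which (H2) applies. The second follows from (2). The third follows from $|\theta_j|\le w^{1-q}|\theta_j|^q$ and $E|\zeta|^q<\infty$.

Under $\nu^{\otimes(p-s)}$, Markov's and Chebyshev's inequalities show that, with probability at least $1/2$, we have $\|\theta\|^2\le Ckw^2$ and $\sum_j\theta_j$ is within $C\sqrt kw$ of its mean. This range is covered by $C\sqrt L$ intervals of length $\sqrt{k/n}$. So there is a number $\mu\asymp kw$ such that
$$\mathcal G=\Big\{\|\theta\|^2\le Ckw^2,\ \Big|\sum_j\theta_j-\mu\Big|\le\sqrt{k/n}\Big\}\quad\text{satisfies}\quad\nu^{\otimes(p-s)}(\mathcal G)\ge c/\sqrt L .$$
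Define $A=a\mu/\sqrt s$ and $\beta_0=A\mathbf 1_S$. Then $\|\beta_0\|=a\mu\asymp\delta c_1\varepsilon_n$.

Let $\rho$ be $\Pi_{\tau_1}$ conditioned on
$$\max_{i\in S}|\beta_i|\le\tau_1,\qquad\theta\in[-w/2,w]^{p-s}\cap\mathcal G.$$
This event has probability at least $c^se^{-Ck}c/\sqrt L$. Since $s+\log L=o(k)$,
$$\rho\le e^{Ck}\,\Pi_{\tau_1}. \tag{10}$$

For any $\beta$, (4) gives $X\Delta=Z\eta$, where
$$\eta_j=\theta_j\quad(j\notin S),\qquad\eta_i=\beta_i+g-A\quad(i\in S),\qquad g=\frac a{\sqrt s}\sum_j\theta_j. \tag{11}$$
On the support of $\rho$ we have $\|\eta_S\|\le\sqrt s\tau_1+a\sqrt{k/n}$, and $a^2k\le1$. Hence, uniformly on this support,
$$n\|\eta_S\|^2=o(s),\qquad v:=\|\eta\|^2\le Ckw^2\le Cc_1\varepsilon_n^2. \tag{12}$$
We take $c_1$ so small that $v\le1/4$.

**Step 2: a second moment bound.** Let $\sigma_\beta^2=1-v$ and $R_*(\beta)=R(\beta,\sigma_\beta)$. Matching the total variance in this way is a device from detection theory [19, 25].

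Under $P_{\beta,\sigma_\beta}$, the rows of $(Z,\xi)$ are i.i.d. centred Gaussian with covariance
$$\Sigma_\eta=\begin{pmatrix}I_p&\eta\\\eta^\top&1\end{pmatrix}.$$
Under $P_0$ their covariance is the identity. The eigenvalues of $\Sigma_\eta$ are at most $3/2$, so $\Sigma_\eta^{-1}+\Sigma_{\eta'}^{-1}-I$ is positive definite. A Gaussian integral gives
$$E_0[R_*(\beta)R_*(\beta')]=\det\big(I-(\Sigma_\eta-I)(\Sigma_{\eta'}-I)\big)^{-n/2}=(1-\langle\eta,\eta'\rangle)^{-n}.$$
Since $(1-x)^{-1}\le e^{2|x|}$ for $|x|\le1/2$, (12) shows that this is at most $e^{o(s)}\exp(2n\sum_j|\theta_j\theta'_j|)$.

Let $\Psi$ be the mean of $\exp(2n\sum_j|\theta_j\theta_j'|)$ when all coordinates of $\theta,\theta'$ are independent with law $\nu$. Using $e^x-1\le xe^x$, $2nw^2\le\gamma L/2$ and (9),
$$\log\Psi\le2pn\,e^{2nw^2}(E_\nu|\theta_j|)^2\le C\,sL^2e^{\gamma L/2}(Le^{-L})^{2\gamma}=o(s/L).$$
The integrand is at least one. So its mean conditional on $\mathcal G\times\mathcal G$ is at most $1+CL(\Psi-1)\le\Psi^{CL}$. Therefore
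$$E_0\Big(\int R_*\,d\rho\Big)^2\le e^{o(s)}. \tag{13}$$

**Step 3: the denominator.** We turn (13) into a high-probability lower bound by concentration, a method that goes back to Frieze [16]. Put $z=Z\eta/\sqrt v$. Call $\beta$ *regular* at $(Z,\xi)$ if
$$\|\xi\|\le2\sqrt n,\qquad\|z\|\le2\sqrt n,\qquad\|\xi-Z\eta\|\ge\sigma_\beta(\sqrt n-3).$$
Let $W(Z,\xi)=\int R_*(\beta)\mathbf 1\{\beta\text{ regular}\}\,d\rho(\beta)$.

Under $P_{\beta,\sigma_\beta}$, each of $\xi$, $z$ and $(\xi-Z\eta)/\sigma_\beta$ is standard Gaussian in $\mathbb R^n$. By Chebyshev's inequality, $\beta$ is then regular with probability at least $3/4$. Thus $E_0W\ge3/4$. The Cauchy–Schwarz inequality and (13) give
$$P_0(W\ge1/2)\ge(16E_0W^2)^{-1}\ge e^{-o(s)}.$$

By Gaussian isoperimetry, if a set has standard Gaussian measure at least $e^{-x}$, then its neighbourhood of radius $\sqrt{2x}+y$ has measure at least $1-e^{-y^2/2}$. Take $y=s^{1/4}$. We obtain a deterministic $t\ge1$ with $t=o(\sqrt s)$ such that, with $P_0$-probability tending to one, there is a point $(Z^\circ,\xi^\circ)$ satisfying
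$$W(Z^\circ,\xi^\circ)\ge1/2,\qquad\|Z-Z^\circ\|_F^2+\|\xi-\xi^\circ\|^2\le t^2 .$$

Let $\mathcal R$ be the set of $\beta$ in the support of $\rho$ that are regular at $(Z^\circ,\xi^\circ)$. We have
$$\log R_*(\beta)=-n\log\sigma_\beta-\frac{v\|\xi\|^2-2\sqrt v\langle\xi,z\rangle+v\|z\|^2}{2\sigma_\beta^2}.$$
For $\beta\in\mathcal R$, passing from $(Z^\circ,\xi^\circ)$ to $(Z,\xi)$ moves $\xi$ and $z$ by at most $t$, and their norms stay below $3\sqrt n$. So $\log R_*(\beta)$ changes by at most $C\sqrt{nv}\,t$. By (12), $nv\le CsL^2$, so this change is $o(\ell)$. At the observed data, therefore,
$$\int_{\mathcal R}R_*(\beta)\,d\rho(\beta)\ge e^{-o(\ell)}. \tag{14}$$

If the variance is known, we need $R(\beta,1)$ in place of $R_*(\beta)$. For $\beta\in\mathcal R$, the observed data satisfy $\|\xi-Z\eta\|\ge\sigma_\beta(\sqrt n-5t)$. As $\log(1-v)+v\ge-v^2$,
$$\log\frac{R(\beta,1)}{R_*(\beta)}=\frac n2\log(1-v)+\frac{v\|\xi-Z\eta\|^2}{2\sigma_\beta^2}\ge-\frac{nv^2}2-5v\sqrt n\,t .$$
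In this case $n\varepsilon_n^4\le\ell$, so $nv^2\le Cc_1^2\ell\le Ck$. The last term is $o(\ell)$.

In both cases, (10), (14) and Lemma 1(i) now give
$$P_0(D\ge e^{-C_1k})\to1, \tag{15}$$
where $C_1$ does not depend on $c_1$. We fix $c_1$ so that, in addition, $2C_1c_1\le(2-\alpha)/5$. We set $u=2C_1k$.

**Step 4: the numerator.** Fix $\kappa\in(0,1/6]$. Let $\mathcal E=\mathcal E^\circ\cap\{\|P_S\xi\|^2\le2s\}$, so that $P_0(\mathcal E)\to1$. For a general parameter, put $\omega^2=\sigma^2+\|\eta\|^2$. Let $B$ be the union of the sets
$$\begin{aligned}
B_0&=\{\omega>10\},\\
B_1&=\{\omega\le10,\ |\beta_i|>\kappa A\text{ for at least }s/2\text{ indices }i\in S\},\\
B_2&=\{\omega\le10,\ \|\eta_S\|>\kappa\|\beta_0\|\},\\
B_3&=\{\|Z\eta\|<\sqrt n\|\eta\|/2\},\\
B_4&=\Big\{\sum\nolimits_j\theta_j\ge\mu/2,\ \|\theta\|^2\le c_2kw^2\Big\}.
\end{aligned}$$
We claim that, for a small constant $c_2>0$ and all $\tau,\sigma$,
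$$\int(1+\omega)\,P_{\beta,\sigma}\big(\mathcal E\cap\{(\beta,\sigma)\in B\}\big)\,d\Pi_\tau(\beta)\le Ce^{-u}. \tag{16}$$

*The set $B_0$.* Under $P_{\beta,\sigma}$ we have $\xi\sim\mathcal N(0,\omega^2I_n)$. So (6) gives
$$P_{\beta,\sigma}(\mathcal E^\circ)\le(3.3/\omega)^n. \tag{17}$$
Thus $B_0$ contributes at most $11e^{-n}$. Outside $B_0$, the weight $1+\omega$ is at most $11$.

*The set $B_1$.* We bound a small ball probability by a Laplace transform, as in [3] and [2, Lemma 5]. By (2),
$$\Pi_\tau(\|\theta\|\le10)\le e^{100\ell}\big(Ee^{-\ell\tau^2\zeta^2}\big)^{p-s}\le\exp\big\{100\ell-cp\min(1,(\sqrt\ell\tau)^\alpha)\big\}.$$
Since $\ell=o(p)$, this is at most $e^{-\ell}\le e^{-u}$ unless $(\sqrt\ell\tau)^\alpha\le C\ell/p$. In that remaining case we use
$$\ell A^2=L\|\beta_0\|^2\ge\varepsilon_n^2\ge\ell/n\ge\ell/p,$$
which gives $(\tau/A)^\alpha\le C(\ell/p)^{1-\alpha/2}$. By (2) and a union bound,
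$$\Pi_\tau(B_1)\le2^s\big\{C\kappa^{-\alpha}(\ell/p)^{1-\alpha/2}\big\}^{s/2}\le e^{-(2-\alpha)\ell/5}\le e^{-u}.$$

*The set $B_2$.* Let $Z_S$ consist of the first $s$ columns of $Z$. Under $P_{\beta,\sigma}$ and given $Z_S$, the vector $\xi$ is Gaussian with mean $Z_S\eta_S$ and covariance $(\sigma^2+\|\theta\|^2)I_n\preceq100I_n$. By (6), $\|Z_S\eta_S\|\ge\sqrt n\|\eta_S\|/2$ except with probability $e^{-n/6}$. On $\mathcal E$, the component of $\xi$ along $Z_S\eta_S$ is at most $\sqrt{2s}$. Hence, on $B_2$,
$$P_{\beta,\sigma}(\mathcal E)\le e^{-n/6}+\exp\big\{-(\kappa\sqrt n\|\beta_0\|/2-\sqrt{2s})^2/200\big\}\le e^{-u},$$
because $n\|\beta_0\|^2\asymp\Gamma\ell$ and $\Gamma\to\infty$.

*The set $B_3$.* For each fixed $\beta$, the defining event has probability at most $e^{-n/6}$, by (6).

*The set $B_4$.* Under $\Pi_\tau$ and given the $|\theta_j|$, the signs are independent and uniform. Hoeffding's inequality gives $\Pi_\tau(B_4)\le\exp\{-\mu^2/(8c_2kw^2)\}$. Since $\mu\asymp kw$, this is at most $e^{-u}$ if $c_2$ is small. This proves (16).

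By (17), $(1+\omega)P_{\beta,\sigma}(\mathcal E^\circ)\le5P_{\beta,\sigma}(\mathcal E^\circ)^{1/2}$. So Lemma 1(ii), (16) and Fubini's theorem give
$$E_0\Big[\mathbf 1_{\mathcal E}\int_B(1+\omega)R\,d\Pi\Big]\le Cue^{-u}.$$
By Markov's inequality and (15), with $P_0$-probability tending to one,
$$\int_B(1+\omega)\,d\Pi[\,\cdot\mid Y]\le e^{-C_1k/2}. \tag{18}$$

**Step 5: conclusion.** Let $(\beta,\sigma)\notin B$. More than $s/2$ indices $i\in S$ satisfy $|\beta_i|\le\kappa A$. At most $s/4$ of the indices in $S$ satisfy $|\eta_i|>2\kappa A$. So some $i\in S$ has both $|\beta_i|\le\kappa A$ and $|\eta_i|\le2\kappa A$. By (11), $|g-A|\le3\kappa A$, and hence
$$\|\beta_S\|\le\|\eta_S\|+\sqrt s\,|g-A|\le4\kappa\|\beta_0\|.$$
Also $g\ge A/2$, which means $\sum_j\theta_j\ge\mu/2$. As the parameter is outside $B_3\cup B_4$,
$$\|X\Delta\|^2\ge n\|\theta\|^2/4\ge c_2nkw^2/4=(c_1c_2\gamma/16)\,n\varepsilon_n^2 .$$
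Since $\kappa$ is arbitrary and $c_1,c_2$ do not depend on it, (18) proves the first claim.

For the posterior mean, (11) gives $\|\beta\|\le\|\beta_0\|+(1+\sqrt p)\|\eta\|\le Cp(1+\omega)$. On the event where (18) holds, $\bar\beta$ therefore exists and
$$\|\bar\beta_S\|\le4\kappa\|\beta_0\|+Cpe^{-C_1k/2}.$$
The last term is $o(\|\beta_0\|)$, because $\log p=o(k)$ and $\varepsilon_n^2\ge1/p$. ∎

*Proof of Corollary 1.* We have $\sqrt nA\lesssim L$, so $\beta_0\in\Theta_s$. Since $\log p=o(n)$, the design (4) is normalised with probability tending to one.

If $v$ has at most $m\ge s$ nonzero entries, then $Xv=Zv'$, where $v'$ has at most $2m$ nonzero entries and $\|v'-v\|\le\delta\sqrt{m/\ell}\,\|v\|$. The singular values of an $n\times2m$ standard Gaussian matrix are within $\sqrt{2m}+y$ of $\sqrt n$, except with probability $2e^{-y^2/2}$ [14]. Take $y=3\sqrt{mL}$ and a union bound over the at most $e^{2mL}$ supports. If $mL=o(n)$ and $m=O(\ell)$, we find that with probability tending to one, for all such $v$,
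$$\big|\,\|Xv\|/\sqrt n-\|v\|\,\big|\le\big(\delta\sqrt{m/\ell}+o(1)\big)\|v\|.$$
For $m=\lceil s\min(L,n/\ell)^{1/2}\rceil$, the right side is $o(\|v\|)$. If $sL^2=o(n)$, we can take instead $m=\lceil M\ell\rceil$ and $\delta=\min\{1,1/(4\sqrt M)\}$.

Finally, $\|\beta_S\|\le\|\beta_0\|/2$ implies $\|\Delta\|\ge\|\beta_0\|/2$. By Theorem 2 and Markov's inequality, the required conclusion holds along suitable realisations of $X$ that have these design properties. ∎

*Proof of Remark 1.* The marginal likelihood ratio at $\hat\tau$ is at least the one at $\tau_1$, which Step 3 bounds below by $e^{-C_1k}$. By (19) below, $\Pi_{\hat\tau}\le e\sum_\tau\Pi_\tau$, where the sum runs over a geometric grid with ratio $1+1/p$ and $O(p\log p)$ points. Summing (16) over this grid gives (18) for the plug-in posterior. Step 5 is unchanged. ∎

### 5.3 Proof of Theorem 3

The normalising sum in (5) lies in $[1/(ep),1]$, so $P(K=s)\ge e^{-\ell}$. Also $R(\beta,\sigma)\ge e^{-1}R(\beta,1)$ for $\sigma\in[1,1+1/n]$. By Lemma 2, $D\ge e^{-C_0\ell}$.

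Let $u=(C_0+1)\ell$ and fix an integer $H\ge2(C_0+1)$. Since $j\log(ep/j)$ increases on $[1,p]$,
$$P(K>Hs)\le ep^2e^{-Hs(L-\log H)}\le e^{-u}.$$
So it suffices to check (8) for scales with $K\le Hs$.

Let $I_0=\{j:\beta_j^2>s/(np)\}$. By (2) and $\alpha(\vartheta-1/2)\ge2$, each $j$ belongs to $I_0$ with probability at most $C(s/p)^2$. This is where the over-shrinking is used. It gives
$$\Pi_\tau(|I_0|\ge Hs)\le(Cs/p)^{Hs}\le e^{-u}.$$

Condition on the $|\beta_j|$, with $|I_0|<Hs$. We have $\sum_{j\notin I_0}\beta_j^2\|X_j\|^2\le2s$. Apply Lemma 4(iii) with $y_j=|\beta_j|X_j$, $\varrho=1$, $d=(H+2)s$, and $W$ the span of the columns in $I_0$. Except with probability $e^{-u}$, the vector $X\beta$ is within squared distance $4(d+2u)$ of the span of at most $2d$ columns. With $m=s+2d$, this implies
$$\|X\Delta\|^2\le N_m(X\Delta)^2+4(d+2u).$$
By Lemma 3, the set $\{N_m(X\Delta)^2>900(mL+u)\}$ satisfies (8). Since $mL+u\lesssim\ell$, the first claim follows.

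Now assume $\mathrm{RIP}((H+1)s)$. Splitting the columns into blocks of size $s$ shows that $XX^\top\preceq(8np/s)I_n$. Let $\beta'$ be $\beta$ with the coordinates in $I_0$ and in the support of $\beta_0$ set to zero. Then $\|\beta'\|^2\le s/n$. The matrix $\sum_j\beta_j'^2X_jX_j^\top$ has operator norm at most $8$ and trace at most $2s$. By Lemma 4(i), $\|X\beta'\|^2\le4s+32u$ except with probability $e^{-u}$. The vector $\Delta-\beta'$ has at most $(H+1)s$ nonzero entries, so
$$\|\Delta\|\le\|\beta'\|+2(\|X\Delta\|+\|X\beta'\|)/\sqrt n .$$
The second claim follows from the first and (8). ∎

### 5.4 Technical lemmas

**Lemma 1** (hyperprior). *(i) Assume (P1), and let $n^{-1/2}p^{-1/\alpha}\le\tau\le n^{-1/2}/2$. For every measurable map $\beta\mapsto\sigma(\beta)\in[1/2,1]$,*
$$D\ge p^{-C}\int R(\beta,\sigma(\beta))\,d\Pi_\tau(\beta).$$
*If the variance is known, this holds with $\sigma(\beta)=1$.*

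*(ii) Assume (P2), let $X$ be normalised or given by (4), and let $\log p\le u\le n/2$. There is an interval $J\subset(0,10]$ such that*
$$\Pi(\sigma\in J)\le Cu,\qquad\int_{\sigma\notin J}P_{\beta,\sigma}(\mathcal E^\circ)^{1/2}\,d\Pi\le Ce^{-u}.$$

*Proof.* (i) If $\tau\le\tau'\le(1+1/p)\tau$, then (H1) gives $h(x/\tau')/\tau'\ge(1+1/p)^{-1}h(x/\tau)/\tau$. Hence
$$\Pi_{\tau'}\ge e^{-1}\Pi_\tau. \tag{19}$$
Also $R(\beta,\sigma)\ge e^{-1}R(\beta,\sigma(\beta))$ whenever $\sigma(\beta)\le\sigma\le(1+1/n)\sigma(\beta)$. Integrate over these two ranges, using (P1) and $n\le p$.

(ii) For $\sigma>10$, Anderson's inequality and (6) give
$$P_{\beta,\sigma}(\mathcal E^\circ)^{1/2}\le(4e/\sigma^2)^{n/4}\le e^{-n/2}(10/\sigma)^{n/2}.$$
In both cases of (P2), the integral over $\sigma>10$ is at most $e^{-n/2}$. If $\Lambda$ is a probability measure, take $J=(0,10]$.

In the Jeffreys case, let $q'=\min(\alpha,1)/2$. Given $\sigma$, and with $\tau$ and $\beta$ integrated out, subadditivity of $x\mapsto x^{q'}$ gives $E\|Y\|^{q'}\le Cp^2\sigma^{q'}$. By Markov's and Jensen's inequalities, the prior mean of $P_{\beta,\sigma}(\|Y\|\ge1)^{1/2}$ given $\sigma$ is at most $Cp\sigma^{q'/2}$. Its integral against $d\sigma/\sigma$ over $(0,e^{-4u/q'})$ is at most $Ce^{-u}$. Take $J=[e^{-4u/q'},10]$. ∎

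The next lemma expresses the logarithmic cost of a small scale. It is the regression counterpart of [2, Lemma 1]; see also [13].

**Lemma 2.** *Let $\vartheta\ge1/\alpha$ and $\tau=n^{-1/2}(s/p)^\vartheta$. For every normalised $X$, every $\beta_0\in\Theta_s$ and all data,*
$$\int R(\beta,1)\,d\Pi_\tau(\beta)\ge e^{-C\ell},$$
*where $C$ depends only on $h$, $F$ and $\vartheta$.*

*Proof.* Let $t=n^{-1/2}$. Define a product law $\rho_0$ as follows. If $\beta_{0,j}\ne0$, then $\beta_j$ is uniform on $[\beta_{0,j}-t,\beta_{0,j}+t]$. Otherwise, $\beta_j$ has the law of $\tau\zeta$ conditioned on $[-t,t]$.

On intervals of the first kind, (H1) and (H2) bound the prior density below by $ct^{-1}(s/p)^{\alpha\vartheta+F(1+\alpha)}$. Also $P(|\tau\zeta|>t)\le Cs/p$. Hence $\rho_0\le e^{C\ell}\Pi_\tau$.

Under $\rho_0$, the $\Delta_j$ are independent and centred. By (2), their variances sum to at most $Cs/n$. Jensen's inequality gives
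$$\log\int R(\beta,1)\,d\rho_0\ge\int\big(\langle\xi,X\Delta\rangle-\|X\Delta\|^2/2\big)\,d\rho_0\ge-Cs.\qquad∎$$

**Lemma 3** (test). *Let $m$ be an integer with $s\le m\le p$, let $u>0$ and $r=30\sqrt{mL+u}$. The event $\{N_m(\xi)\le r/2\}$ has $P_0$-probability at least $1-e^{-mL}$. Its $P_{\beta,\sigma}$-probability is at most $e^{-u}$ if $\sigma\le10$ and $N_m(X\Delta)>r$.*

*Proof.* There are at most $e^{mL}$ sets $I$ of size $m$, and each satisfies $P_0(\|P_I\xi\|>\sqrt m+2\sqrt{mL})\le e^{-2mL}$. For the second claim, choose $|I|\le m$ with $\|P_IX\Delta\|>r$. The component of $\xi$ along $P_IX\Delta$ is Gaussian, with mean above $r$ and variance at most $100$. It is at most $r/2$ with probability at most $e^{-r^2/800}$. ∎

**Lemma 4** (random signs). *Let $e_1,e_2,\dots$ be independent uniform signs, and let $u,\varrho>0$.*

*(i) If $0\preceq T\preceq I$, then $P(e^\top Te>2\operatorname{tr}T+4u)\le e^{-u}$.*

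*(ii) Suppose that each of $y_1,\dots,y_m$ is at distance more than $\varrho$ from the span of the preceding ones. Let $P'$ be the projection onto their span. For every fixed $y$, with probability at least $1-e^{-m/8}$,*
$$\Big\|P'\Big(y+\sum_ie_iy_i\Big)\Big\|^2>m\varrho^2/4 .$$

*(iii) Let $y_1,\dots,y_p\in\mathbb R^n$, let $W$ be a subspace, and let $d>0$ satisfy $d\ge\dim W+\varrho^{-2}\sum_j\operatorname{dist}(y_j,W)^2$. With probability at least $1-e^{-u}$, the vector $V=\sum_je_jy_j$ is within squared distance $4\varrho^2(d+2u)$ of the span of at most $2d$ of the $y_j$.*

*Proof.* (i) For a standard Gaussian vector $G$,
$$E\exp(e^\top Te/4)=E\exp(\langle T^{1/2}G,e\rangle/\sqrt2)\le E\exp(G^\top TG/4)=\det(I-T/2)^{-1/2}\le\exp(\operatorname{tr}T/2).$$
Apply Markov's inequality.

(ii) Let $f_1,\dots,f_m$ be the Gram–Schmidt basis. The coordinate along $f_i$ equals $e_i\langle y_i,f_i\rangle$ plus a function of $e_{i+1},\dots,e_m$. Reveal the signs in decreasing order of the index. Given the past, each coordinate exceeds $\varrho$ in absolute value with probability at least $1/2$. By the Azuma–Hoeffding inequality, at least $m/4$ of them do so, except with probability $e^{-m/8}$.

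(iii) By scaling, assume $\varrho=1$. Let $\mathbf Y$ have columns $y_j$. Put $\Sigma=\mathbf Y\mathbf Y^\top$ and $T=\mathbf Y^\top(I+\Sigma)^{-1}\mathbf Y$, so that $0\preceq T\preceq I$. The matrix $\Sigma(I+\Sigma)^{-1}$ is bounded above by both $I$ and $\Sigma$. Splitting its trace over $W$ and $W^\perp$ gives
$$\operatorname{tr}T=\operatorname{tr}\Sigma(I+\Sigma)^{-1}\le d.$$

We use a determinantal sampling identity from [15, Lemma 5], whose short proof we recall. The Cauchy–Binet formula gives
$$\det(I+x\Sigma)=\sum_{U\subset\{1,\dots,p\}}x^{|U|}\det(\mathbf Y_U^\top\mathbf Y_U).$$
Draw $U$ with probability $\det(\mathbf Y_U^\top\mathbf Y_U)/\det(I+\Sigma)$. Differentiating at $x=1$ gives $E|U|=\operatorname{tr}T\le d$. Applying the same formula with $V$ as an extra column gives
$$\det(I+\Sigma+VV^\top)-\det(I+\Sigma)=\sum_U\det(\mathbf Y_U^\top\mathbf Y_U)\operatorname{dist}(V,\operatorname{span}\mathbf Y_U)^2 .$$
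The left side equals $\det(I+\Sigma)\,V^\top(I+\Sigma)^{-1}V$. So the mean over $U$ of the squared distance is $e^\top Te$. Since $P(|U|\le2d)\ge1/2$, some $U$ with $|U|\le2d$ has squared distance at most $2e^\top Te$. Conclude by (i). ∎

**Lemma 5** (small terms are controlled by large ones). *Let $b_j\ge0$ be a function of $|\zeta_1|,\dots,|\zeta_{j-1}|$, for $1\le j\le p$. Put $t_j=b_j^2\zeta_j^2$ and $N=\#\{j:t_j>1\}$. There is a constant $C$, depending only on $h$, such that for all $u>0$*
$$P\Big(\sum_jt_j\mathbf 1_{t_j\le1}>C(N+u)\Big)\le e^{-u}.$$

*Proof.* Let $\lambda=\min\{1,1/(4C_h)\}$. Given the past, (2) yields $E[t_j\mathbf 1_{t_j\le1}]\le C_hP(t_j>1)$. Hence, still conditionally,
$$E\exp(\lambda t_j\mathbf 1_{t_j\le1}-\mathbf 1_{t_j>1})\le1+2\lambda E[t_j\mathbf 1_{t_j\le1}]-(1-e^{-1})P(t_j>1)\le1.$$
So $\exp(\lambda\sum_jt_j\mathbf 1_{t_j\le1}-N)$ has mean at most one. Apply Markov's inequality. ∎

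**Lemma 6** (sparse projections of heavy-tailed sums). *There is a constant $C_*$, depending only on $h$, with the following property. Let $x_1,\dots,x_p\in\mathbb R^n$ be arbitrary and $V=\sum_j\zeta_jx_j$. Let $P'_I$ be the projection onto the span of $\{x_j:j\in I\}$. For all $u\ge1$ and $r>0$,*
$$P\Big(\|V\|>C_*r,\ \max_{|I|\le C_*u}\|P'_IV\|\le r\Big)\le2e^{-u}.$$

*Proof.* Let $\varrho=r/\sqrt u$, $m=\lceil8u\rceil$ and $y_j=|\zeta_j|x_j$. Go through $j=1,\dots,p$ in order. Let $W_{j-1}$ be the span of the vectors selected before step $j$, and select $y_j$ if $\operatorname{dist}(y_j,W_{j-1})>\varrho$. Let $N$ be the number of selected vectors and $W$ their span.

Apply Lemma 5 with $b_j=\operatorname{dist}(x_j,W_{j-1})/\varrho$. Except with probability $e^{-u}$,
$$\varrho^{-2}\sum_j\operatorname{dist}(y_j,W)^2\le C(N+u).$$
Condition on values of the $|\zeta_j|$ for which this holds. The signs remain independent and uniform.

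Suppose that $N\ge m$. Let $I$ consist of the first $m$ selected indices, and condition also on the signs outside $I$. By Lemma 4(ii), $\|P'_IV\|^2>m\varrho^2/4\ge2r^2$ except with probability $e^{-u}$.

Suppose that $N<m$. Then Lemma 4(iii) applies with $d=C'u$. Except with probability $e^{-u}$, some $I$ with $|I|\le2C'u$ satisfies
$$\|V\|^2\le\|P'_IV\|^2+4(C'+2)r^2.$$
In both cases the event in the statement fails once $C_*$ is large enough. ∎

**Lemma 7** (from prediction to estimation). *Let $u\ge1$ and $m=\lceil8u\rceil$. Let $X$ satisfy $\mathrm{RIP}(s+m)$, and let $\beta_0$ have support $S_0$ with $|S_0|\le s$. There is a constant $C$, depending only on $h$, such that for all $\tau,r>0$*
$$\Pi_\tau\big(\|X\Delta\|\le\sqrt n\,r,\ \|\Delta\|>Cr\big)\le2e^{-u}.$$

*Proof.* Let $x_j=X_j/\sqrt n$ and $\varrho=2r/\sqrt u$. Split the complement of $S_0$ into the set $I$ of indices with $|\beta_j|>\varrho$ and the remaining set $I'$. By Lemma 5 with $b_j=\tau/\varrho$, except with probability $e^{-u}$,
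$$\sum_{j\in I'}\beta_j^2\le C\varrho^2(|I|+u).$$
Condition on values of the $|\beta_j|$ for which this holds.

Suppose that $|I|\ge m$, and take $m$ indices from $I$. By the RIP, each corresponding $x_j$ is at distance at least $1/2$ from the span of the others. Condition on the remaining signs and apply Lemma 4(ii) with $\varrho/2$. This gives $\|X\Delta\|^2/n>m\varrho^2/16\ge2r^2$, except with probability $e^{-u}$.

Suppose that $|I|<m$. Then $\sum_{j\in I'}\beta_j^2\le C'm\varrho^2$ with $C'\ge1$. The vector $(\beta_j^2/(C'\varrho^2))_{j\in I'}$ has entries in $[0,1]$ and sum at most $m$. It is therefore a convex combination of indicators of sets of size at most $m$. By the RIP, the matrix $\sum_{j\in I'}\beta_j^2x_jx_j^\top$ has operator norm at most $4C'\varrho^2$ and trace at most $4C'm\varrho^2$. By Lemma 4(i), except with probability $e^{-u}$,
$$\Big\|\sum_{j\in I'}\beta_jx_j\Big\|^2\le4C'\varrho^2(2m+4u)\lesssim r^2 .$$
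If moreover $\|X\Delta\|\le\sqrt n\,r$, the RIP gives $\|\Delta_{I\cup S_0}\|\lesssim r$. Finally, $\|\Delta_{I'}\|^2\le C'm\varrho^2\lesssim r^2$. ∎
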